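\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{roadmap}{Roadmap}
\numberwithin{equation}{section}

\title{Principal values of the Riesz transform and rectifiability in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

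\begin{document}

\begin{abstract}
We characterize the sets of finite $(Q-1)$-dimensional measure, in an arbitrary Carnot group of homogeneous dimension $Q\ge3$, on which the Carnot Riesz transform has principal values almost everywhere. They are the intrinsically rectifiable sets whose Jones square function is finite almost everywhere. Neither Ahlfors regularity nor positive lower density is assumed.

In the Heisenberg groups $\HH^n$, $n\ge2$, these are exactly the rectifiable sets, as in Tolsa's Euclidean theorem. In every Carnot group, closed sets of positive measure with this property are non-removable for Lipschitz harmonic functions.
\end{abstract}

\maketitle

\section{Introduction}

A guiding principle of geometric harmonic analysis is that the Riesz transform recognizes rectifiable sets. For $E\subset\R^n$ with $\cH^{n-1}(E)<\infty$ it has two classical forms. The first says that $E$ is rectifiable exactly when the truncated Riesz transforms of $\cH^{n-1}|_E$ converge almost everywhere on $E$. That convergence forces rectifiability was proved by Mattila and Preiss \cite{MP} for sets of positive lower density, and by Tolsa \cite{T08} in general. The second, due to Nazarov, Tolsa and Volberg \cite{NTV1,NTV2}, derives rectifiability from $L^2$ boundedness and identifies the removable sets of finite measure for Lipschitz harmonic functions. Its Ahlfors regular version was recently extended to all codimensions \cite{OAI}. See \cite{Mat} for a survey.

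Let $\G$ be a Carnot group of homogeneous dimension $Q\ge3$, and let $\Gamma$ be the fundamental solution of a sub-Laplacian. The Riesz kernel is now the horizontal gradient $\mathsf R=\nabla_\G\Gamma$, whose role in removability goes back to \cite{CM}. In place of antisymmetry it has \emph{dilation antisymmetry}: $\mathsf R\circ\delta_{-1}=-\mathsf R$. Boundedness on intrinsic $C^{1,\alpha}$ graphs was obtained in $\HH^1$ by Chousionis, F\"assler and Orponen \cite{CFO}, and in step $2$ by Chousionis, Li and Zhang \cite{CLZ}. It can fail on intrinsic Lipschitz graphs of $\HH^1$ \cite{CLY2}. In the converse direction, Hoffman and Jaye \cite{HJ} deduced a Carleson condition on vertical $\beta$-numbers from the boundedness of a whole class of operators in $\HH^n$. Cao \cite{Cao} has just shown that in codimension one this condition is equivalent to the boundedness of the Heisenberg Riesz transform alone. All these results concern Ahlfors regular measures.

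In this paper we prove the first form of the principle for arbitrary sets of finite measure, in every Carnot group. Put $k=Q-1$, and let $\rho=\Gamma^{1/(2-Q)}$ be the gauge. In $\HH^n$ with its standard sub-Laplacian, $\rho$ is a multiple of the Kor\'anyi norm. For a finite measure $\mu$ set
\begin{gather*}
\cR_\ve\mu(x)=\int_{\rho(y^{-1}x)>\ve}\mathsf R(y^{-1}x)\,d\mu(y),\qquad
\Theta^*(\mu,x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^k},\\
\beta_\mu(x,r)^2=\inf_P\frac1{r^k}\int_{B(x,r)}\Big(\frac{d(y,P)}r\Big)^2d\mu(y),
\end{gather*}
where $P$ ranges over vertical hyperplanes. A set is \emph{rectifiable} if countably many $C^1_\G$ hypersurfaces cover it up to an $\cH^k$-null set.

\begin{theorem}\label{main}
Let $\G$ be a Carnot group with $Q\ge3$, let $\mu$ be a finite Borel measure on $\G$, and let $E$ be a Borel set on which $0<\Theta^*(\mu,\cdot)<\infty$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
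\item $\cR_\ve\mu(x)$ has a finite limit as $\ve\to0$ for $\mu$-a.e.\ $x\in E$.
\item $E$ is rectifiable, and $\int_0^1\beta_\mu(x,r)^2\,\frac{dr}r<\infty$ for $\mu$-a.e.\ $x\in E$.
\item For every smooth, $(1-Q)$-homogeneous, dilation antisymmetric kernel $\mathsf K$ on $\G\setminus\{0\}$, every strongly homogeneous norm $\|\cdot\|$, and every finite signed measure $\nu$, the limit
\[
\lim_{\ve\to0}\int_{\|y^{-1}x\|>\ve}\mathsf K(y^{-1}x)\,d\nu(y)
\]
exists and is finite for $\mu$-a.e.\ $x\in E$.
\end{enumerate}
\end{theorem}

The main implication is (a)$\Rightarrow$(b). Its hypothesis concerns one kernel applied to one measure, and says nothing about the adjoint. Positive lower density is part of the conclusion. The assumption on $\Theta^*$ holds almost everywhere when $\mu=\cH^k|_E$ is finite. In $\HH^n$, $n\ge2$, the strong geometric lemma of Chousionis, Li and Young \cite{CLY1} makes the integral condition in (b) automatic. This gives:

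\begin{corollary}\label{cor:sets}
Let $E\subset\G$ be a Borel set with $\cH^{Q-1}(E)<\infty$, and let $\mu=\cH^{Q-1}|_E$.
\begin{enumerate}
\item If $E$ is purely unrectifiable, then $\cR_\ve\mu$ diverges $\mu$-almost everywhere.
\item If $\G=\HH^n$ with $n\ge2$, then $E$ is rectifiable if and only if $\cR_\ve\mu$ converges $\mu$-almost everywhere.
\end{enumerate}
\end{corollary}

Theorem \ref{main} also has a consequence for removability.

\begin{corollary}\label{cor:rem}
Suppose that the conditions of Theorem \ref{main} hold and $\mu(E)>0$. Then there are compact sets $F\subset E$, with $\mu(E\setminus F)$ arbitrarily small, such that the Riesz transform is bounded on $L^2(\mu|_F)$. No closed set containing $E$ is removable for Lipschitz harmonic functions.
\end{corollary}

On the graphs considered in \cite{CFO,CLZ} the $\beta$-numbers decay like a power of $r$. Corollary \ref{cor:rem} needs only square summability, and it allows any step. For rectifiable subsets of $\HH^n$, $n\ge2$, its conclusion also follows from \cite{Cao,CLY1}.

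The main obstacle in proving (a)$\Rightarrow$(b) is that the Riesz transform need not see holes. In $\HH^1$, give a vertical plane through the origin any density depending only on the central coordinate. All doubly truncated Riesz transforms then vanish on the plane. We overcome this by starting from a flat blow-up of \emph{maximal} density, normalized to be $1$. Every nearly flat blow-up is then dominated by the perimeter measure of a smooth hypersurface, so the deficit ``area minus mass'' has a sign. The deficit is conserved from scale to scale up to quadratic errors, and the Riesz transform shows that these errors are summable. On the other hand, losing flatness costs a linear amount of deficit. Most points must therefore remain flat at all scales.

Several tools come from earlier work. Our flatness coefficients are a variant of Tolsa's $\alpha$-numbers \cite{T09}. Symmetric blow-ups appear in \cite{MP}, derivatives of smoothly truncated Riesz transforms are used in \cite{T08,RT}, and the Bessel inequality for Lipschitz bumps is used as in \cite{NTV1}. Linearizing about a plane and invoking a Liouville theorem is the method of \cite{OAI,Cao}. For Ahlfors regular measures in $\HH^n$, \cite{Cao} also uses iterated group differences, quadratic errors under changes of plane, and a passage from $\beta$-numbers to $\alpha$-numbers. The last step to rectifiability is Merlo's criterion \cite{Mer}.

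We do not decide whether $L^2$ boundedness alone implies rectifiability when the lower density vanishes. We also note that our proof needs the truncations in (a) to be taken with the gauge.

\begin{roadmap}
Section \ref{sec:prelim} collects background and introduces the flatness coefficients. In Section \ref{sec:lin} we linearize mass, area and singular integrals about a flat measure. Section \ref{sec:sq} sums the resulting estimates over a stopping region. Theorem \ref{main} is proved in Section \ref{sec:proof}, and its corollaries in Section \ref{sec:rem}.
\end{roadmap}

\section{Preliminaries}\label{sec:prelim}

\subsection{Carnot groups}
We use exponential coordinates, in which Haar measure $dx$ is Lebesgue measure. Let $X_1,\dots,X_m$ be the horizontal frame; $m\ge2$ because $Q\ge3$. Write $\nabla=\nabla_\G$, $\Delta=\sum X_i^2$ and $X_e=\sum e_iX_i$. Distances and balls refer to the Carnot--Carath\'eodory metric $d$. The dilations are $\delta_t$, $t\in\R$, and a homogeneous norm is \emph{strongly homogeneous} if it is $\delta_{-1}$-invariant. The projection to the first layer is $\pi:\G\to\R^m$. An \emph{affine function} on $\G$ is an affine function of $\pi$.

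We normalize $\Gamma$ so that $-\Delta\Gamma$ is the Dirac mass. Off the origin $\Gamma$ is smooth, positive and $(2-Q)$-homogeneous, and $\Gamma(p^{-1})=\Gamma(\delta_{-1}p)=\Gamma(p)$; see \cite[Chapter 5]{BLU} and \cite[Section 2]{CLZ}. Throughout,
\[
r_j=2^{-j},\qquad \mu_{x,r}(A)=r^{-k}\mu(x\,\delta_rA).
\]
Measures converge weakly. Implicit constants may depend on $\G$ and on the kernels in use.

We use the standard density theorems \cite[2.10.19]{Fed}. For a finite measure $\mu$ and a Borel set $A$, we have $\Theta^*(\mu,\cdot)<\infty$ and $\Theta^*(\mu|_{\G\setminus A},\cdot)=0$ at $\cH^k$-a.e.\ point of $A$. Where $0<\Theta^*(\mu,\cdot)<\infty$, the measures $\mu$ and $\cH^k$ have the same null sets. Where the lower density $\Theta_*$ is also positive, the Lebesgue differentiation theorem holds.

\subsection{Hypersurfaces and flat measures}
A $C^1_\G$ hypersurface is locally the zero set of a continuous function $\Phi$ with continuous nonvanishing horizontal gradient. Its perimeter measure $\cP_\Phi$ is determined by
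\begin{equation}\label{div}
\int_{\{\Phi>0\}}\nabla f\,dx=-\int f\,\frac{\nabla\Phi}{|\nabla\Phi|}\,d\cP_\Phi.
\end{equation}
A \emph{flat measure} is a measure $\sigma=t\cP_\ell$, where $t>0$ is its \emph{density} and $\ell$ is affine with $e=\nabla\ell$ a unit vector. Here $\cP_\ell$ is Euclidean surface measure on the vertical hyperplane $P=\{\ell=0\}$, and $|\ell|=d(\cdot,P)$. The letters $t,\ell,e,P$ always refer to $\sigma$ and inherit its indices.

The measure $\cP_\Phi$ is locally $k$-Ahlfors regular, and at each point of its support its blow-ups converge to a flat measure of density $1$; see \cite{FSS03} and \eqref{div}. Together with the density theorems, this gives the first part of the next statement. The second part is Merlo's theorem \cite{Mer}.

\begin{theorem}\label{rect}
Suppose $0<\Theta^*(\mu,\cdot)<\infty$ on $E$.
\begin{enumerate}
\item If $E$ is rectifiable, then for $\mu$-a.e.\ $x\in E$ the measures $\mu_{x,r}$ converge, as $r\to0$, to a flat measure whose plane contains $0$. On $\{\Phi=0\}$ its density is $\frac{d\mu}{d\cP_\Phi}(x)$.
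\item If for $\mu$-a.e.\ $x\in E$ we have $\Theta_*(\mu,x)>0$ and all limits of $\mu_{x,r}$ as $r\to0$ are flat, then $E$ is rectifiable.
\end{enumerate}
\end{theorem}

Suppose $\|\Phi-\ell\|_{C^1(B(0,2R))}\le\ve$ with $\ve$ small. Then $e\cdot\nabla\Phi/|\nabla\Phi|=1+O_R(\ve^2)$. For Lipschitz $f$ supported in $B(0,R)$, \eqref{div} gives
\begin{equation}\label{flux}
\int f\,d(\cP_\Phi-\cP_\ell)=\int(\one_{\{\ell>0\}}-\one_{\{\Phi>0\}})X_ef\,dx+O_R(\ve^2\|f\|_\infty).
\end{equation}
Taking $f=\xi-\ell X_e\xi$, for which $X_ef=-\ell X_e^2\xi$, we obtain
\begin{equation}\label{area}
\int\xi\,d\cP_\Phi=\int\xi\,d\cP_\ell+\int\ell X_e\xi\,d\cP_\Phi+O_R(\ve^2\|\xi\|_{C^2}).
\end{equation}

\subsection{Flatness coefficients}
Given a Radon measure $\mu$ and a flat measure $\sigma$, let
\[
\alpha_\sigma(0,1)=\sup_f\int f\,d(\mu-\sigma)+\Big(\int\ell(y)^2\,(100-d(0,y))_+\,d\mu(y)\Big)^{1/2},
\]
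the supremum being over $1$-Lipschitz $f$ vanishing outside $B(0,100)$. Define $\alpha_\sigma(x,r)$ by applying this to $\mu_{x,r}$ and $\sigma_{x,r}$. Set
\[
\alpha(x,r)=\inf_\sigma\alpha_\sigma(x,r),\qquad
\hat\alpha(x,r)=\min\{\alpha_\sigma(x,r):t=1,\ x\in P\}.
\]
Then $\beta_\mu\le\alpha\le\hat\alpha$. Both $\alpha_\sigma$ and $\hat\alpha$ are continuous under weak convergence. Say that $(y,s)$ is \emph{inside} $(x,r)$ if $d(x,y)+100s\le100r$. In that case
\begin{equation}\label{mono}
\alpha_\sigma(y,s)\le(r/s)^{k+2}\alpha_\sigma(x,r).
\end{equation}
Call $\sigma$ \emph{regular} for $(x,r)$ if $\frac14\le t\le4$ and $|\ell(x)|\le10r$. Put $|\sigma-\sigma'|=|t-t'|+\min_\pm\sup_{B(0,1)}|\ell\pm\ell'|$. Fix a smooth $\xi_0$ with $\one_{B(0,20)}\le\xi_0\le\one_{B(0,30)}$. For a signed measure $\eta$ let $[\eta]=\max_p|\int\xi_0p\,d\eta|$, over the monomials $p$ in $\pi$ of degree at most $2$.

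\begin{lemma}\label{planes}
Let $\sigma$ be regular for $(0,1)$ and let $\sigma'$ be flat. If $[\sigma-\sigma']$ is small enough, then
\[
|\sigma-\sigma'|\lesssim[\sigma-\sigma']\lesssim\alpha_\sigma(0,1)+\alpha_{\sigma'}(0,1).
\]
If $\alpha_\sigma(0,1)+|\sigma-\sigma'|\lesssim1$, then $\alpha_{\sigma'}(0,1)\le\alpha_\sigma(0,1)+C|\sigma-\sigma'|$.
\end{lemma}

\begin{proof}
The plane $P'$ must meet $\supp\xi_0$. Choose the sign of $\ell'$ to minimize $a=\sup_{B(0,1)}|\ell-\ell'|$. If $a>0$, the function $\xi_0\ell'(\ell'-\ell)/a$ is a bounded combination of the functions $\xi_0p$. Its integral is $0$ against $\sigma'$ and $a^{-1}\int\xi_0\ell'^2\,d\sigma\gtrsim a$ against $\sigma$. Thus $a\lesssim[\sigma-\sigma']$. Testing with $\xi_0$ and using \eqref{flux} bounds $|t-t'|$. The last assertion follows from \eqref{flux} and the triangle inequality.
\end{proof}

In particular $\alpha(x,r)$ is attained whenever some regular $\sigma$ has $\alpha_\sigma(x,r)$ small. We will also use the lemma along chains. Suppose each $(x_i,2^ir)$ is inside the next, and $\sigma_i$ is regular for it with $\ve_i=\alpha_{\sigma_i}(x_i,2^ir)$ small. Then
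\begin{equation}\label{chain}
\alpha_{\sigma_0}(x_l,2^lr)\lesssim\ve_0+\dots+\ve_l.
\end{equation}

\subsection{Kernels}
Call $K\in C_c^\infty(B(0,1))$ a \emph{null kernel} if its integral over every vertical hyperplane through $0$ vanishes. Write
\[
K_r\mu(x)=r^{-k}\int K(\delta_{1/r}(y^{-1}x))\,d\mu(y).
\]
For flat $\sigma$, the function $K_r\sigma$ depends only on $\ell/r$ and vanishes on $P$.

Fix a smooth nonincreasing function $\varphi$ of $\rho$, equal to $1$ near $0$ and supported in $B(0,1)$. For $\mathsf K$ as in Theorem \ref{main}, the kernel $(\varphi-\varphi\circ\delta_2)\mathsf K$ is null. We reserve the letter $H$ for
\[
H=(\varphi-\varphi\circ\delta_2)\,\mathsf R.
\]
Let $\Gamma_1$ be the smooth function of $\rho$ that agrees with $\Gamma$ outside $B(0,1)$ and satisfies $\nabla\Gamma_1=(1-\varphi)\nabla\Gamma$. Put $\Gamma_r=r^{2-Q}\Gamma_1\circ\delta_{1/r}$. Then
\[
H=\nabla(\Gamma_{1/2}-\Gamma_1),\qquad \omega:=-\Delta\Gamma_1=\nabla\varphi\cdot\nabla\Gamma\ge0,\qquad\int\omega\,dx=1.
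\]
Since $H$ is a gradient and $\operatorname{div}H=\omega-2^Q\omega\circ\delta_2$, there are smooth functions $\kappa_e$ with
\begin{equation}\label{kappa}
H_r\sigma=t\,\kappa_e(\ell/r)\,e,\qquad\kappa_e(0)=0,\qquad\kappa_e'(0)=-\int_{\{e\cdot\pi=0\}}\omega<0.
\end{equation}
The inequality is strict because the plane contains a horizontal line through $0$, and $\nabla\Gamma\ne0$ on that line by homogeneity. It is uniform in $e$ by compactness.

\section{Linearization about a flat measure}\label{sec:lin}

For a flat measure $\sigma$ and a test function $\xi$ define the \emph{deficit}
\[
\cD_\sigma(\xi)=\int\xi\,d\cP_\ell+\frac1t\int\ell X_e\xi\,d\mu-\int\xi\,d\mu.
\]
In view of \eqref{area}, this is a first order expression for area minus mass.

Next let $K$ be a null kernel. Since $K_s\sigma=0$ on $P$,
\begin{equation}\label{expand}
\int\xi K_s\mu\,d\mu=\int V\,d\mu+\int\xi K_s(\mu-\sigma)\,d(\mu-\sigma),\qquad\int V\,d\sigma=0,
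\end{equation}
where $V(y)=t\,G(y,s,e,\ell(y)/s)$ and
\[
G(y,s,e,u)=\xi(y)\int_{\{e\cdot\pi(w)=u\}}K(w)\,dw+\int_{\{e\cdot\pi(w)=-u\}}\xi(y\,\delta_sw)K(w)\,dw.
\]
We replace $G$ by its first order Taylor polynomial in $u$ and set
\[
W_\sigma(y)=t\,G(y,s,e,0)+t\,\frac{\ell(y)}s\,\partial_uG(y,s,e,0),\qquad
\Lambda_s(\xi,\sigma)=\int W_\sigma\,d\mu.
\]
Both $\cD_\sigma$ and $\Lambda_s$ are linear in $\xi$, independent of the sign of $\ell$, and compatible with translations and dilations. Write $\|\xi\|_{x,r}=\|\xi(x\,\delta_r\,\cdot)\|_{C^{10}(B(0,3))}$.

\begin{lemma}\label{lin}
Let $\sigma$ be regular for $(x,r)$, with $\alpha_\sigma(x,r)\le\ve$ and $\ve$ small. Let $\supp\xi\subset B(x,2r)$, $\|\xi\|_{x,r}\le1$ and $0<s\le r$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\Lambda_s(\xi,\sigma)|\lesssim\frac sr\,\ve r^k$ and $|\cD_\sigma(\xi)|\lesssim(\ve+|t-1|)r^k$.
\item $|\int\xi K_s\mu\,d\mu-\Lambda_s(\xi,\sigma)|\lesssim_{s/r}\ve^2r^k$.
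\item If $\alpha_{\sigma'}(x,r)\le\ve$, then
\[
|\Lambda_s(\xi,\sigma)-\Lambda_s(\xi,\sigma')|\lesssim\tfrac sr\,\ve^2r^k,\qquad
|\cD_\sigma(\xi)-\cD_{\sigma'}(\xi)|\lesssim\ve^2r^k.
\]
\item If $\xi=0$ on $P$, then $|\Lambda_s(\xi,\sigma)|\lesssim\frac sr\,\ve^2r^k$. If also $\nabla\xi=0$ on $P$, then $|\cD_\sigma(\xi)|\lesssim\ve^2r^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $(x,r)=(0,1)$. The function $G$ is smooth in all its variables, including at $s=0$. For $s=0$ it is even in $u$ and vanishes at $u=0$. Moreover, with $v=\nabla\xi(y)$,
\begin{align*}
\partial_s\partial_uG(y,0,e,0)&=\frac{d}{du}\Big|_{u=0}\int_{\{e\cdot\pi(w)=-u\}}(v\cdot\pi(w))K(w)\,dw\\
&=\frac d{da}\Big|_{a=0}\frac1{|e+av|}\int_{\{(e+av)\cdot\pi=0\}}K=0,
\end{align*}
because $K$ is null. By Taylor's formula in $s$, the function $W_\sigma$ and its derivatives up to order two in $(y,t,\ell)$ are $O(s)$. It is supported in $B(0,3)$, and $|V-W_\sigma|\lesssim\ell^2/s^2$. In particular $\int W_\sigma\,d\sigma=0$. This gives (i), the bound for $\cD_\sigma$ being immediate. With \eqref{expand} it also gives (ii).

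Apply (ii) with a flat measure $\sigma'$ in place of $\mu$. It shows that $\sigma'\mapsto\int W_\sigma\,d\sigma'$ vanishes to second order at $\sigma'=\sigma$. Its second derivatives are $O(s)$, so $|\int W_\sigma\,d\sigma'|\lesssim s|\sigma-\sigma'|^2$. In (iii) we have $|\sigma-\sigma'|\lesssim\ve$, and hence
\[
\Lambda_s(\xi,\sigma)-\Lambda_s(\xi,\sigma')=\int(W_\sigma-W_{\sigma'})\,d(\mu-\sigma')+\int W_\sigma\,d\sigma'=O(s\ve^2).
\]
Likewise, replacing $\mu$ by $\sigma'$ changes $\cD_\sigma(\xi)-\cD_{\sigma'}(\xi)$ by $O(\ve^2)$. After the replacement this difference is $O(\ve^2)$, by \eqref{area} with $\Phi=\ell'$.

If $\xi=0$ on $P$, then $V=\xi K_s\sigma$ vanishes to second order on $P$. So does $W_\sigma$, whence $|W_\sigma|\lesssim s\ell^2$. If also $\nabla\xi=0$ on $P$, then $|\xi|+|\ell X_e\xi|\lesssim\ell^2$. This proves (iv).
\end{proof}

The linearized problem will turn out to be a Neumann problem.

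\begin{lemma}\label{liouville}
Let $\ell=e\cdot\pi$ and $B_R^+=B(0,R)\cap\{\ell>0\}$, in any Carnot group. Let $w$ be smooth and harmonic on $\{\ell\ge0\}$, with $X_ew=0$ on $\{\ell=0\}$. If $\int_{B_R^+}w^2\lesssim R^{Q+3}$ for $R\ge1$, then $w$ is affine.
\end{lemma}

\begin{proof}
We induct on the step $q$. For $q=1$ use even reflection. For $q\ge2$ let $Y$ be the central subgroup given by the last layer. For $z\in Y$ the function $D_zw=w(\cdot\,z)-w$ solves the same problem.

There is a horizontal curve $\gamma$ from $0$ to $z$ in $\{\ell\ge0\}$: move far along $X_e$, follow a translate of any horizontal curve from $0$ to $z$, and move back. Integrating along $x\gamma$ and then using Caccioppoli's inequality, we get for large $R$
\[
\|D_zw\|_{L^2(B_R^+)}\lesssim_z\|\nabla w\|_{L^2(B_{2R}^+)}\lesssim R^{-1}\|w\|_{L^2(B_{4R}^+)}.
\]
Hence all iterated differences of sufficiently high order vanish.

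Suppose the largest order of a nonzero difference is $p\ge1$. Differences of order $p$ descend to $\G/Y$, and their root mean squares on $B_R^+$ are $O(R^{1/2})$. By induction they are affine, and therefore constant. So there is a difference $w'$ of order $p-1$ with $D_zw'=c(z)$, where $c$ is a nonzero linear function on $Y$. Then
\[
R^q|c(z)|=|c(\delta_Rz)|\lesssim R^{-Q/2}\|w'\|_{L^2(B^+_{CR})}\lesssim R^{3/2},
\]
which is impossible. Thus $w$ itself descends to $\G/Y$, and induction applies.
\end{proof}

Fix a sequence $\xi_1,\xi_2,\dots$ such that every element of $C_c^\infty(\G)$ is the limit of a subsequence. Given $\mu$, $\sigma$ and $N$, and taking $K=H$, put
\[
\xi^\circ=\xi-\frac{\int\xi\,d\mu}{\int\xi_0\,d\mu}\,\xi_0,\qquad
\Lambda^{(N)}(\xi)=\sum_{j\ge0}\Lambda_{r_j}(\xi,\sigma)+\sum_{-N\le j<0}\int\xi H_{r_j}\mu\,d\mu.
\]

\begin{lemma}\label{compact}
Let $\mu_n$ be Radon measures and $\sigma_n$ flat measures with $\frac12\le t_n\le2$ and $|\ell_n(0)|\le7$. Let $0<\ve_n\to0$ and $N_n\to\infty$. Computing all quantities with $\mu_n$ and $\sigma_n$, assume that
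\[
\alpha_{\sigma_n}(0,2^l)\le2^{l/2}\ve_n\quad(0\le l\le N_n),\qquad
\cD_{\sigma_n}(\xi_i^\circ)=o(\ve_n)\quad\text{for each }i.
\]
Assume also that either $\Lambda^{(N_n)}(\xi_i^\circ)=o(\ve_n)$ for each $i$, or $\beta_{\mu_n}(0,R)=o(\ve_n)$ for each $R$. Then along a subsequence there are flat measures $\sigma_n'$ with $|\sigma_n'-\sigma_n|=O(\ve_n)$ and $(\mu_n-\sigma_n')/\ve_n\to0$ in distributions.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $t_n\to t$, $\ell_n\to\ell$, and $(\mu_n-\sigma_n)/\ve_n$ tends to a distribution $\eta$. After a translation $\ell=e\cdot\pi$, so that $P$ is a subgroup. Write $X=X_e$. Since $\mu_n\to t\cP_\ell$, the Cauchy--Schwarz inequality allows us to assume that
\begin{equation}\label{phigrowth}
\frac{\ell_n\mu_n}{\ve_n}\to\phi\,\cP_\ell,\qquad\int_{B(0,R)}\phi^2\,d\cP_\ell\lesssim R^{k+3}\quad(R\ge1).
\end{equation}
Because $\int\xi^\circ d\mu_n=0$, we have
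\[
t_n\cD_{\sigma_n}(\xi^\circ)=\int\ell_nX_{e_n}\xi^\circ\,d\mu_n-\int\xi^\circ\,d(\mu_n-\sigma_n).
\]
Hence $\langle\eta,\xi\rangle=\int\phi X\xi\,d\cP_\ell$ whenever $\int\xi\,d\cP_\ell=0$. That is,
\begin{equation}\label{eta}
\eta=c\,\cP_\ell-X(\phi\,\cP_\ell)
\end{equation}
for a constant $c$. It suffices to show that $\phi$ is affine. For then we extend it so that $X\phi=0$, and $\sigma_n'=(t_n+c\ve_n)\cP_{\ell_n-\ve_n\phi/t}$ has the required properties by \eqref{flux}.

Under the hypothesis on $\beta$, let $\ell_n''$ define an optimal plane in $B(0,R)$, with $R$ large. Up to sign, $\ell_n''\to\ell$. Write $\ell_n=a_n\ell_n''+A_n$ with $A_n$ affine and $\nabla A_n\perp\nabla\ell_n''$. The norm of $A_n$ in $L^2(\mu_n|_{B(0,R)})$ is $O(\ve_n)$, so its coefficients are $O(\ve_n)$. The norm of $\ell_n''$ is $o(\ve_n)$. Thus $\phi$ is affine on each $P\cap B(0,R)$.

Now assume the hypothesis on $\Lambda^{(N_n)}$. For small $r$, Lemma \ref{lin}(i) gives $\Lambda_r(\xi^\circ,\sigma_n)=O(r\ve_n)$. For large $r\le2^{N_n}$, the function $H_r\sigma_n$ is $O(|\ell_n|/r)$, and $H_r(\mu_n-\sigma_n)$ has Lipschitz constant $O(r^{-1/2}\ve_n)$ on $B(0,r)$. So $\int\xi^\circ H_r\mu_n\,d\mu_n=O(r^{-1/2}\ve_n)$. These bounds are uniform on bounded sets of test functions. We may therefore divide by $\ve_n$ and pass to the limit term by term. By \eqref{expand}, \eqref{eta} and \eqref{kappa},
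\begin{equation}\label{limiteq}
\sum_{j\in\mathbb Z}\int\xi\,\big(e\cdot H_{r_j}\eta+\kappa_e'(0)\,r_j^{-1}\phi\big)\,d\cP_\ell=0
\qquad\text{whenever }\int\xi\,d\cP_\ell=0.
\end{equation}
The term $c\,\cP_\ell$ contributes nothing here, and we discard it from $\eta$.

We next solve $-\Delta v=\eta$ with
\begin{equation}\label{vgrowth}
\int_{B(0,R)}v^2\,dx\lesssim R^{Q+3}\qquad(R\ge1).
\end{equation}
Let $v(x)=\int X^y[\Gamma(y^{-1}x)]\,\phi(y)\,d\cP_\ell(y)$, where for $d(0,y)>1$ we subtract from the kernel its affine Taylor polynomial at $x=0$. By \eqref{phigrowth} and a dyadic decomposition, the region $d(0,y)>2R$ and the subtracted terms with $d(0,y)\le2R$ contribute $O(R^{3/2})$ on $B(0,R)$. The square of what remains is at most
\[
C\log\frac{4R}{|\ell(x)|}\int_{B(0,2R)}\frac{\phi(y)^2}{d(x,y)^k}\,d\cP_\ell(y).
\]
Its integral over $B(0,R)$ is $\lesssim R\int_{B(0,2R)}\phi^2\,d\cP_\ell$. This proves \eqref{vgrowth}.

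Set $v_r(x)=\int v(x\,\delta_rw)\,\omega(w)\,dw$. Since $\Gamma_r$ is invariant under inversion, $H_r\eta=\nabla(v_{r/2}-v_r)$, and \eqref{limiteq} telescopes. The second horizontal derivatives of $v_R$ are $O(R^{-1/2})$ on $B(0,R)$, so the large scale end disappears. Hence, for $\xi$ of mean zero on $P$ and dyadic $r$,
\begin{equation}\label{renorm}
\lim_{r\to0}\int\xi\,\big(Xv_r+\kappa_e'(0)\,r^{-1}\phi\big)\,d\cP_\ell=0.
\end{equation}

Left convolution with a function in $C_c^\infty(P)$ preserves \eqref{vgrowth}, \eqref{renorm} and the equation $\Delta v=X(\phi\cP_\ell)$. Limits of affine functions are affine, so we may assume that $\phi$ is smooth. The plane $P$ is noncharacteristic. Solving for the Taylor series in $\ell$ and applying Borel's lemma, we find $g\in C^\infty(\G)$ such that $g=\phi$ and $Xg=0$ on $P$, and $\Delta g$ vanishes to infinite order on $P$. Then $v^0=v-g\one_{\{\ell>0\}}$ has smooth sub-Laplacian, so it is smooth.

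Let $\tilde\omega(w)=\omega(w^{-1})$. For $x\in P$, locally uniformly,
\[
Xv_r(x)=Xv^0(x)+\frac1r\int_{\{\ell<0\}}\big(\phi(x)-r\,\nabla g(x)\cdot\pi(w)\big)X\tilde\omega(w)\,dw+O(r).
\]
We have $\int_{\{\ell<0\}}X\tilde\omega=\int\omega\,d\cP_\ell=-\kappa_e'(0)$. The function $\pi X\tilde\omega$ is $\delta_{-1}$-invariant, so its integral over $\{\ell<0\}$ is half its total integral, namely $-e/2$. Since $Xg=0$ on $P$, \eqref{renorm} says that $Xv^0$ equals a constant $c'$ on $P$. Thus $v-c'\ell$ satisfies the hypotheses of Lemma \ref{liouville} on each side of $P$. It is affine on each side, and so its jump $\phi$ is affine.
\end{proof}

We now turn this into an inequality. Given $n$ and $N$, let $\Omega$ denote either of the quantities
\begin{equation}\label{Omega}
\Omega_1=\max_i\big(|\cD_\sigma(\xi_i^\circ)|+|\Lambda^{(N)}(\xi_i^\circ)|\big),\qquad
\Omega_2=\max_i|\cD_\sigma(\xi_i^\circ)|+\max_{1\le R\le2^n}\beta_\mu(0,R),
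\end{equation}
where $i$ ranges over the indices $i\le n$ with $\supp\xi_i\subset B(0,2^n)$.

\begin{proposition}\label{onestep}
There is $C_1$ such that for each $s\in(0,\frac14]$ the following holds for all sufficiently large $n$. Let $\sigma$ be flat with $\frac12\le t\le2$ and $|\ell(0)|\le7$. Let $N\ge n$, and suppose that
\[
\cA:=\max_{0\le l\le N}2^{-l/2}\alpha_\sigma(0,2^l)\le1/n.
\]
Then, with $S=\{y\in B(0,100):|\ell(y)|\ge s\}$,
\[
\alpha(0,1)^2\le C_1s^2\Big(\cA^2+\int_{B(0,101)}\alpha(z,s)^2\,d\sigma(z)\Big)+C_1\mu(S)+n\,\Omega^2.
\]
\end{proposition}

\begin{proof}
Suppose there are counterexamples $\mu_n,\sigma_n$ for a sequence $n\to\infty$, and put $\ve_n=\cA$. Since $\alpha(0,1)\le\cA$, we have $\ve_n>0$ and $\Omega=o(\ve_n)$. Take $\sigma'=\sigma_n'$ from Lemma \ref{compact}, and drop the index $n$ from the measures. Smooth functions in a bounded set then have integrals $o(\ve_n)$ against $\mu-\sigma'$.

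Let $\{z_i\}$ be a maximal $2s$-separated subset of $P\cap B(0,100+2s)$. Apply Lemma \ref{planes} at $(z_i,s/2)$ to $\sigma'$ and a minimizer there. Since $[\,\cdot\,]$ involves only smooth functions,
\[
a_i:=\alpha_{\sigma'}(z_i,s/2)\lesssim\alpha(z_i,s/2)+o(\ve_n).
\]
By \eqref{mono}, $\sum_is^ka_i^2\lesssim\int_{B(0,101)}\alpha(z,s)^2\,d\sigma+o(\ve_n^2)$.

Take smooth bumps $\zeta_i$ adapted to $B(z_i,4s)$ whose sum is $1$ on $B(0,100)\setminus S$. For $f$ as in the definition of $\alpha$, write
\[
f=\sum_if(z_i)\zeta_i+\sum_i(f-f(z_i))\zeta_i+f\cdot\Big(1-\sum_i\zeta_i\Big).
\]
Against $\mu-\sigma'$ the three terms give $o(\ve_n)$, $O(\sum s^{k+1}a_i)$ and $O(\mu(S))=O_s(\ve_n^2)$. Also
\[
\int_{B(0,100)}\ell'^2\,d\mu\lesssim\sum_is^{k+2}a_i^2+\mu(S).
\]
As $\sum_is^k\lesssim1$, we conclude that $\alpha_{\sigma'}(0,1)^2\lesssim s^2\sum s^ka_i^2+\mu(S)+o(\ve_n^2)$, with a constant independent of $s$. This is a contradiction if $C_1$ is large.
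\end{proof}

\section{A square function estimate on stopping regions}\label{sec:sq}

Let $\tau>0$ be small and $J\in\mathbb N$. Let $B(0,1)\supset F_0\supset F_1\supset\cdots$ be Borel sets, with $F_0\neq\emptyset$ and $F_j=\emptyset$ for $j>J$. Assume that every $x\in F_j$ satisfies
\begin{equation}\label{live}
\hat\alpha(x,r_i)\le\tau\quad(-1\le i\le j),\qquad\sum_{i=-1}^j\alpha(x,r_i)^2\le\tau.
\end{equation}
In particular $\mu(B(x,r))\lesssim r^k$ for $r_j\le r\le150$. Constants in this section do not depend on $\tau$ or $J$.

For each $j\ge0$ fix a maximal $r_j$-separated subset of $\G$. A \emph{ball of generation $j$} is a pair $B=(x_B,r_B)$ with $x_B$ in this set and $r_B=r_j$. For each generation fix a smooth partition of unity with $\zeta_B\ge0$, $\supp\zeta_B\subset B(x_B,2r_B)$ and $\|\zeta_B\|_B\lesssim1$. Let $\cG_j$ consist of the balls of generation $j$ with $d(x_B,F_j)<6r_j$, and put
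\[
\cG=\bigcup_j\cG_j,\qquad\chi_j=\sum_{B\in\cG_j}\zeta_B,\qquad
\alpha_B=\alpha(x_B,r_B),\qquad\cE=\sum_{B\in\cG}\alpha_B^2r_B^k.
\]
Then $\chi_j=1$ wherever $d(\cdot,F_j)\le4r_j$, and in particular on $\supp\chi_{j+1}$. For $B\in\cG$ let $\sigma_B$ attain $\alpha_B$. By \eqref{live}, \eqref{mono} and Lemma \ref{planes},
\[
\alpha_B+|t_B-1|\lesssim\tau,\qquad|\ell_B(x_B)|\le7r_B.
\]

Call $B\in\cG_j$ a \emph{boundary ball} if $\chi_{j+1}(z_B)\ne1$ for some $z_B\in P_B\cap B(x_B,2r_B)$. Otherwise call it \emph{inner}, and let $z_B$ be any point of $P_B$ within $7r_B$ of $x_B$. In either case fix a smooth bump $u_B\ge0$ adapted to $B(z_B,r_B)$ with $\int u_B\,d\mu=r_B^k$. These bumps have bounded overlap in each generation. Consequently, for any point $x$ and $j\ge i$,
\begin{equation}\label{count}
\sum\{r_B^k:B\in\cG_j,\ d(x_B,x)\le Ar_i\}\lesssim_Ar_i^k.
\end{equation}
Since $d(y,F_j)/r_j$ at least doubles with each generation, we also have
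\begin{equation}\label{overlap}
\#\{j:\ d(y,F_j)\le Ar_j,\ \ d(y,F_{j+l})\ge r_{j+l}\}\lesssim_{A,l}1\qquad(y\in\G).
\end{equation}

Put $\lambda_B=\alpha_B^2$ for inner balls and $\lambda_B=\tau$ for boundary balls. We claim that
\begin{equation}\label{lambda}
\sum_{B\in\cG}\lambda_Bu_B\lesssim\tau\,\one_{B(0,15)},\qquad\text{and hence}\qquad\sum_{B\text{ boundary}}r_B^k\lesssim1.
\end{equation}
Indeed, on the support of $u_B$ for a boundary ball of generation $j$ we have $d(\cdot,F_j)\le9r_j$ and $d(\cdot,F_{j+1})\ge r_j$, so \eqref{overlap} applies. For inner balls, fix $y$ and let $j$ be the last generation in which some $u_B(y)\ne0$. One point $x\in F_j$ lies within $22r_B$ of the centers of all balls with $u_B(y)\neq0$. For these balls $\alpha_B\lesssim\alpha(x,2r_B)$, and \eqref{live} applies.

Fix a null kernel $K$. For $B\in\cG_j$ define the two-component functionals
\[
L_B(\xi)=\Big(\cD_{\sigma_B}(\xi),\ \sum_{i\ge j}\Lambda_{r_i}(\xi,\sigma_B)\Big),\qquad
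L_j(\xi)=\sum_{B\in\cG_j}L_B(\xi\zeta_B).
\]
Superscripts will denote components. Let $g_j=\chi_jK_{r_j}\mu$ and $f=\sum_jg_j$.

\begin{lemma}\label{tele}
There are linear functionals $Z_B$, depending only on $\xi\zeta_B$, such that $|Z_B(\xi)|\lesssim\lambda_Br_B^k\|\xi\|_B$ and
\begin{equation}\label{star}
L_i(\xi)=\Big(0,\int\xi\sum_{j\ge i}g_j\,d\mu\Big)+\sum_{j\ge i}\sum_{B\in\cG_j}Z_B(\xi)
\end{equation}
for all smooth $\xi$ and all $i\ge0$. Moreover, for $B\in\cG_j$,
\begin{equation}\label{terminal}
Z_B^1(\xi)=\cD_{\sigma_B}\big(\xi\zeta_B(1-\chi_{j+1})\big)+O(\alpha_B^2r_B^k\|\xi\|_B).
\end{equation}
\end{lemma}

\begin{proof}
For $B\in\cG_j$ define
\[
Z_B(\xi)=L_B(\xi\zeta_B)-\Big(0,\int\xi\zeta_BK_{r_j}\mu\,d\mu\Big)-\sum_{B'\in\cG_{j+1}}L_{B'}(\xi\zeta_B\zeta_{B'}).
\]
Since $\chi_j=1$ on $\supp\chi_{j+1}$, summation gives \eqref{star}. Each $B'$ that contributes is inside $B$. By Lemma \ref{lin}(ii),(iii), up to an error $O(\alpha_B^2r_B^k\|\xi\|_B)$ we may replace the integral by $\Lambda_{r_j}(\xi\zeta_B,\sigma_B)$ and each $\sigma_{B'}$ by $\sigma_B$. What remains is
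\[
\Big(\cD_{\sigma_B}(\xi'),\ \sum_{i>j}\Lambda_{r_i}(\xi',\sigma_B)\Big),\qquad\xi'=\xi\zeta_B(1-\chi_{j+1}).
\]
For a boundary ball we bound this by Lemma \ref{lin}(i). For an inner ball $\xi'$ vanishes to second order on $P_B$, because $1-\chi_{j+1}\ge0$, and we use Lemma \ref{lin}(iv).
\end{proof}

From \eqref{lambda} we know that $\cE\lesssim\tau$. The point of the next result is to gain a power of $\tau$.

\begin{proposition}\label{square}
Suppose there is a closed set $F\supset F_0$ with $\mu(B(0,200)\setminus F)\le\tau^2$, such that one of the following holds for all $y\in F$:
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item $\big|\sum_{j=0}^iH_{r_j}\mu(y)\big|\le\tau$ for all $i\ge0$;
\item $\hat\alpha(y,r_j)\le\tau$ for all $j\ge0$, and $\sum_{j\ge0}\beta_\mu(y,r_j)^2\le\tau^2$.
\end{enumerate}
If $\tau$ is small enough, then
\[
\sum_{j\ge1}\int_{F_{j-1}}\alpha(x,r_j)^2\,d\mu(x)\lesssim\cE\lesssim\tau^2.
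\]
\end{proposition}

\begin{proof}
The first inequality follows from \eqref{mono}. For the second, take $K=H$. Fix a small dyadic $s$, then a large $n$ as in Proposition \ref{onestep}, and then let $\tau$ be small. We use $\Omega_1$ under (H1) and $\Omega_2$ under (H2). For $B\in\cG_i$ we will apply that proposition at $(x_B,r_B)$, with $\sigma=\sigma_B$ and $N=i$. Denote the resulting objects by $\cA_B$, $S_B$, $\Omega_B$, with $S_B$ in the original coordinates.

\emph{Discarded balls.} Discard $B\in\cG_i$ if $i<n+2$. Also discard it if, with $r_j=2sr_i$, some $z\in P_B\cap B(x_B,101r_i)$ has $d(z,F_j)>4r_j$. In the second case $\mu(B(z,r_j))\gtrsim_sr_i^k$, and by \eqref{overlap} these sets have overlap bounded in terms of $s$. So the discarded balls satisfy $\sum r_B^k\lesssim_{s,n}1$, and they contribute $O_{s,n}(\tau^2)$ to $\cE$. Below, sums over $B$ run over the remaining balls.

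\emph{Other scales.} Choose $x\in F_i$ within $6r_i$ of $x_B$. Let $B_0=B$, and for $1\le l\le i$ choose $B_l\in\cG_{i-l}$ centered within $r_{i-l}$ of $x$. By \eqref{chain},
\[
\cA_B\lesssim\sum_{l=0}^i2^{-l/2}\alpha_{B_l}+2^{-i/2}\tau\lesssim\tau.
\]
So Proposition \ref{onestep} applies. By Cauchy--Schwarz and \eqref{count}, $\sum\cA_B^2r_B^k\lesssim\cE+\tau^2$. Since $B$ was not discarded, each pair $(z,sr_i)$ with $z\in P_B\cap B(x_B,101r_i)$ is inside a ball of $\cG$ of radius $2sr_i$. Hence
\[
\sum_B\int_{B(x_B,101r_B)}\alpha(z,sr_B)^2\,d\sigma_B(z)\lesssim\cE.
\]
The constants in these two bounds do not depend on $s$ or $n$.

\emph{Mass far from the plane.} Every $y\in F\cap B(x_B,101r_B)$ satisfies $|\ell_B(y)|\lesssim\tau r_B$. Under (H2) this follows from Lemma \ref{planes} and $\hat\alpha(y,4r_B)\le\tau$. Under (H1), let $r$ be a fixed large dyadic multiple of $r_B$. Then \eqref{kappa} gives
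\[
|\ell_B(y)|/r\lesssim|H_r\sigma_B(y)|\le|H_r\mu(y)|+C\alpha_{\sigma_B}(x_B,r)\lesssim\tau.
\]
Therefore $sr_B/2\le d(\cdot,F)\le106r_B$ on $S_B$, and
\[
\sum_B\mu(S_B)\lesssim_s\mu(B(0,200)\setminus F)\le\tau^2.
\]

\emph{The terms $\Omega_B$.} We claim that $\sum\Omega_B^2r_B^k\lesssim_n\tau^2$. Under (H2), the argument for \eqref{lambda} gives $\sum_B\beta_\mu(x_B,2^nr_B)^2u_B\lesssim\tau^2$. Integrating this handles the $\beta$-numbers.

Under (H1) we need the bound $\|f\|_{L^2(\mu)}\lesssim\tau$. Write
\[
f=\sum_i(\chi_i-\chi_{i+1})M_i,\qquad M_i=\sum_{j=0}^iH_{r_j}\mu.
\]
On $F$ we have $|f|\le\tau$. On $\supp\chi_i$ we have $|M_i|\lesssim1$, because $M_i$ is $C/r_i$-Lipschitz near $F_i$. The bound follows from the smallness of $\mu(B(0,200)\setminus F)$.

Fix one of the finitely many test functions $\xi$ in \eqref{Omega}, and let $\xi_B$ be $\xi^\circ$ transplanted to $B\in\cG_i$. It has $\mu$-mean zero, and $\chi_j=1$ on its support for $j\le i-n$. By Lemma \ref{lin}(ii),(iii), in $L_{i-n}(\xi_B)$ we may replace every flat measure by $\sigma_B$, and the terms $\Lambda_{r_j}$ with $j<i$ by $\int\xi_BH_{r_j}\mu\,d\mu$. The error is $O_n(\cA_B^2r_B^k)$. So \eqref{star} gives
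\begin{equation}\label{coeff}
r_B^k\big(\cD_\sigma,\Lambda^{(i)}\big)(\xi^\circ)=\Big(0,\int\xi_Bf\,d\mu\Big)+\sum_{j\ge i-n}\sum_{B'\in\cG_j}Z_{B'}(\xi_B)+O_n(\cA_B^2r_B^k),
\end{equation}
where the left side is computed after rescaling $B$ to $(0,1)$.

Let $h=\sum_{B'\in\cG}Z_{B'}(1)\,r_{B'}^{-k}u_{B'}$. By \eqref{lambda}, $\|h\|_{L^2(\mu)}\lesssim\tau$. Put
\[
m_{BB'}=\min\{r_B/r_{B'},\,(r_{B'}/r_B)^{k+1}\}
\]
if $d(x_B,x_{B'})\le2^{n+1}(r_B+r_{B'})$, and $m_{BB'}=0$ otherwise. For $B'$ of generation at least $i-n$, compare $\xi_B$ with the constant $\xi_B(x_{B'})$. For larger $B'$, use the mean zero of $\xi_B$ and the smoothness of $u_{B'}$. This shows that the double sum in \eqref{coeff} equals
\[
\int\xi_Bh\,d\mu+O_n\Big(r_B^k\sum_{B'}m_{BB'}\lambda_{B'}\Big).
\]
By \eqref{count}, $\sum_{B'}m_{BB'}\lesssim_n1$ and $\sum_Bm_{BB'}r_B^k\lesssim_nr_{B'}^k$. Schur's test and \eqref{lambda} therefore give
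\[
\sum_Br_B^k\Big(\sum_{B'}m_{BB'}\lambda_{B'}\Big)^2\lesssim_n\sum_{B'}\lambda_{B'}^2r_{B'}^k\lesssim\tau^2.
\]
We also have $|\int\xi_B\xi_{B'}\,d\mu|\lesssim_nm_{BB'}r_B^k$. Schur's test for this Gram matrix yields Bessel's inequality
\[
\sum_Br_B^{-k}\Big|\int\xi_B\psi\,d\mu\Big|^2\lesssim_n\|\psi\|_{L^2(\mu)}^2.
\]
Apply it to $h$, and under (H1) also to $f$. Under (H2) only the first component of \eqref{coeff} is needed. Since $\sum\cA_B^4r_B^k\lesssim\tau^2$, the claim follows.

Summing Proposition \ref{onestep} with weights $r_B^k$, we obtain $\cE\le Cs^2\cE+C_{s,n}\tau^2$. The sum $\cE$ is finite, so choosing $s$ small completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

The implication (c)$\Rightarrow$(a) is trivial. We will show that each of (a) and (b) implies
\begin{equation}\label{alphasum}
\Theta_*(\mu,x)>0\quad\text{and}\quad\sum_{j\ge0}\alpha(x,r_j)^2<\infty\qquad\text{for $\mu$-a.e.\ }x\in E,
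\end{equation}
and that \eqref{alphasum} implies (b) and (c). By exhaustion, to prove \eqref{alphasum} it is enough to show that every subset of $E$ of positive measure has a further subset of positive measure on which both properties hold. The properties are unaffected by translating, dilating, or multiplying $\mu$ by a constant.

\subsection{A flat blow-up of maximal density}
Assume (a). By Egorov's theorem, any subset of $E$ of positive measure contains a compact set $F$ of positive measure on which $\cR_\ve\mu$ converges uniformly and $\sup_rr^{-k}\mu(B(x,r))$ is bounded.

Let $\cT$ be the family of all limits $\nu=\lim\mu_{x_n,s_n}$, where $x_n\in\G$, $s_n\to0$ and $(\mu|_{\G\setminus F})_{x_n,s_n}\to0$. It is closed under $\nu\mapsto\nu_{y,r}$ and under weak limits. It has a nonzero element, by the density theorems. Its members satisfy $\nu(B(y,r))\le Mr^k$ for a fixed $M$.

For $\psi\in C_c^\infty(0,\infty)$ put
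\[
U_\psi(x)=\int\psi(\rho(y^{-1}x))\,\mathsf R(y^{-1}x)\,d\nu(y).
\]
The kernel $\psi(\rho)\mathsf R$ is a superposition of differences of sharp truncations. By uniform convergence on $F$, each $U_\psi$ vanishes at every limit of points of the rescaled sets $F$. In particular $U_\psi$ and all $H_r\nu$ vanish on $\supp\nu$.

\begin{lemma}\label{flatexists}
The family $\cT$ contains a flat measure.
\end{lemma}

\begin{proof}
Let $0\ne\nu\in\cT$. By Theorem \ref{rect}(1), it suffices to find a smooth $C^1_\G$ hypersurface of positive $\nu$-measure. If $\operatorname{div}U_\psi(x)\ne0$ for some $\psi$ and some $x\in\supp\nu$, then near $x$ the zero set of a component of $U_\psi$ is such a hypersurface.

Otherwise, since $\Gamma$ is harmonic off the origin, for all $\psi$ and all $x\in\supp\nu$ we have
\[
\int\big(\psi'(\rho)\,\rho^{1-Q}\,|\nabla\rho|^2\big)(y^{-1}x)\,d\nu(y)=0.
\]
Let $\psi$ increase from $0$ to $1$ on a given interval, and return to $0$ on $[R,2R]$. The second interval contributes $O(1/R)$. Letting $R\to\infty$, we find that $\nabla\Gamma(y^{-1}x)=0$ for all distinct $x,y\in\supp\nu$.

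By homogeneity the Euclidean gradient of $\Gamma$ never vanishes. So at each point some iterated horizontal derivative of $\Gamma$ of positive order is nonzero. Choosing one of least order shows that $\{\nabla\Gamma=0\}$ is covered by the countably many hypersurfaces $\{X^I\Gamma=0,\ \nabla X^I\Gamma\ne0\}$. Since $\nu$ has no atoms, a translate of one of them has positive measure.
\end{proof}

The densities of the flat members of $\cT$ are bounded, and by closedness their supremum is attained. Multiplying $\mu$ by a constant, we assume that \emph{the maximal density is $1$}.

\subsection{The deficit of a blow-up}
In the next two lemmas all coefficients are computed with $\nu$.

\begin{lemma}\label{structure}
For every $R\ge1$ there is $R'>R$ with the following property. Let $\nu\in\cT$, and let $\sigma$ be flat with $|\ell(0)|\le10$ and $|t-1|+\alpha_\sigma(0,R')\le\ve$, where $\ve$ is small in terms of $R$. Then there is a smooth $\Phi$ on $B(0,4R)$, vanishing wherever $H_{R'}\nu$ does, such that $\|\Phi-\ell\|_{C^2}\lesssim_R\ve$ and $\nu\le\cP_\Phi$ on this ball. For $\xi$ supported in $B(0,R)$,
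\begin{equation}\label{sign}
\cD_\sigma(\xi)=\int\xi\,d(\cP_\Phi-\nu)+O_R(\ve^2\|\xi\|_{C^2}).
\end{equation}
\end{lemma}

\begin{proof}
Take $R'$ so large that on $B(0,4R)$ the values of $\ell/R'$ lie well within an interval on which $\kappa_e'<0$. Put $\Phi=R'\kappa_e^{-1}(t^{-1}e\cdot H_{R'}\nu)$. The estimate for $\Phi-\ell$ follows from \eqref{kappa}, since $H_{R'}(\nu-\sigma)$ is $O_R(\ve)$ in $C^2$.

On this ball $\nu$ is supported in $\{\Phi=0\}$, so by its growth it is absolutely continuous with respect to $\cP_\Phi$. Its blow-ups belong to $\cT$. Theorem \ref{rect}(1) and maximality give $\nu\le\cP_\Phi$.

Testing with a bump and using \eqref{flux}, we see that the positive measure $\cP_\Phi-\nu$ has mass $O_R(\ve)$ on $B(0,R)$. Also $|\ell|\lesssim_R\ve$ on $\{\Phi=0\}$. Hence $\int\ell X_e\xi\,d(t^{-1}\nu-\cP_\Phi)=O_R(\ve^2\|\xi\|_{C^1})$, and \eqref{sign} follows from \eqref{area}.
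\end{proof}

Fix a smooth $\psi_1$, supported in $B(0,1)$, with $\one_{B(0,1/2)}\le\psi_1\le1$. Let $\psi_R=\psi_1\circ\delta_{1/R}$. The next lemma says that a loss of flatness of size $\tau$ requires a deficit of size $\tau$.

\begin{lemma}\label{harnack}
There are a dyadic $R\ge2$ and $\tau_0>0$ with the following property. Let $0<\tau\le\tau_0$ and $\nu\in\cT$. Suppose that $H_r\nu(0)=0$ for all $r$, and that
\[
\hat\alpha(0,2^l)\le\tau\le\hat\alpha(0,1)\qquad(l\ge1).
\]
If $\sigma$ attains $\hat\alpha(0,2)$, then $\cD_\sigma(\psi_R)\ge\tau/R$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\nu_n,\sigma_n,\tau_n$ with $R=2^n$, and we may let $\tau_n\to0$ as fast as we wish. By \eqref{chain}, $\alpha_{\sigma_n}(0,2^l)\lesssim(l+1)\tau_n$. Apply Lemma \ref{structure} with $R=2^n$. As $\cD_{\sigma_n}(\psi_{2^n})<2^{-n}\tau_n$, the positive measure in \eqref{sign} has mass $o(\tau_n)$ on $B(0,2^{n-1})$. Therefore
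\begin{equation}\label{nodeficit}
\cD_{\sigma_n}(\xi)=o(\tau_n)\quad\text{uniformly on bounded sets of test functions.}
\end{equation}
Since $H_r\nu_n=0$ on $\supp\nu_n$, Lemma \ref{lin} shows that $\Lambda_r(\xi,\sigma_n)$ is both $O_r(\tau_n^2)$ and $O(r\tau_n)$. Thus $\Lambda^{(n)}(\xi^\circ)=o(\tau_n)$. Lemma \ref{compact} now provides flat measures $\sigma_n'$ with $(\nu_n-\sigma_n')/\tau_n\to0$.

Let $\Phi_n$ be given by Lemma \ref{structure} with $R=200$. By \eqref{nodeficit}, $(\cP_{\Phi_n}-\nu_n)(B(0,100))=o(\tau_n)$. Write $\Phi_n=\ell_n'+\tau_nh_n$. Along a subsequence $\ell_n'\to\ell$ and $h_n\to h$ locally uniformly. For $\xi$ supported in $B(0,800)$,
\[
\int\xi h\,d\cP_\ell=\lim\int\xi h_n\,d\nu_n=-\lim\frac1{\tau_n}\int\xi\ell_n'\,d(\nu_n-\sigma_n')=0.
\]
So $h=0$ on $\{\ell=0\}$. Consequently $\ell_n'=o(\tau_n)$ on the set $\{|\ell_n'|\le\tau_n|h_n|\}\cap B(0,400)$. Within that ball, this set contains the origin, the support of $\nu_n$, and all points where $\Phi_n$ and $\ell_n'$ have different signs. By \eqref{flux}, $\alpha_{\cP_{\ell_n'}}(0,1)=o(\tau_n)$. Moving the plane by $o(\tau_n)$ so that it contains $0$, we get $\hat\alpha(0,1)=o(\tau_n)$, a contradiction.
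\end{proof}

\subsection{Condition (a) implies \eqref{alphasum}}
Take a sequence as in the definition of $\cT$ that converges to $\cP_{\ell_0}$, where $\ell_0(0)=0$. To lighten notation, write $\mu$ and $F$ for the $n$-th rescaled measure and set. We fix a small $\tau$ and then take $n$ large. Constants may depend on the number $R$ from Lemma \ref{harnack}.

Let $F_*$ be the set of $x\in F\cap B(0,1)$ such that
\[
|\ell_0(x)|\le\ve_n,\qquad\mu(B(x,r)\setminus F)\le\ve_nr^k\quad(0<r\le1/\ve_n).
\]
If $\ve_n\to0$ slowly enough, the $5r$-covering lemma gives $\mu(B(0,1)\setminus F_*)\to0$. The set $F_*$ has two useful features.
\begin{itemize}
\item For each fixed $r>0$, $\hat\alpha(\cdot,r)\to0$ uniformly on $F_*$ as $n\to\infty$.
\item If $x\in F_*$ and $r\le1$ vary with $n$, then $\mu_{x,r}$ subconverges to some $\nu\in\cT$ with $H_s\nu(0)=0$ for all $s$.
\end{itemize}
For $0\le j\le J$ let $F_j$ be the set of points of $F_*$ that satisfy \eqref{live}. For large $n$ we have $F_0=F_*$, and (H1) holds. Proposition \ref{square} gives $\cE\lesssim\tau^2$. We will show that
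\begin{equation}\label{survive}
\mu(F_0\setminus F_J)\lesssim\tau\qquad\text{uniformly in }J.
\end{equation}
Since $\mu(F_0)\gtrsim1$, a set of positive measure then satisfies \eqref{live} for all $j$. This proves \eqref{alphasum}.

By Proposition \ref{square} and Chebyshev's inequality, the points lost through the second condition in \eqref{live} have measure $O(\tau)$. It remains to treat the set $A$ of points $x$ such that $x\in F_{j-1}$ and $\hat\alpha(x,r_j)>\tau$ for some $1\le j\le J$. For all large $n$, independently of $J$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $B\in\cG$, and $\xi\ge0$ is supported in $B(x_B,2r_B)$ with $\|\xi\|_B\le1$, then $\cD_{\sigma_B}(\xi)\ge-C\tau^2r_B^k$.
\item Let $x\in A$ and $j$ be as above, let $\sigma$ attain $\hat\alpha(x,r_{j-1})$, and let $\xi_x=\psi_R(\delta_{1/r_j}(x^{-1}\,\cdot))$. Then $Rr_j\le1$ and $\cD_\sigma(\xi_x)\ge\tau r_j^k/(2R)$.
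\end{enumerate}
To see this, take a sequence of exceptions with $n\to\infty$ and $\tau$ fixed, rescale, and pass to a limit in $\cT$. In case (i), the first feature of $F_*$ and \eqref{chain} verify the hypothesis of Lemma \ref{structure} with $\ve\lesssim\tau$, and the limit contradicts \eqref{sign}. In case (ii), the same feature forces $j\to\infty$, and the limit contradicts Lemma \ref{harnack}.

Put $\lambda_B'=\alpha_B^2$ for inner balls and $\lambda_B'=\tau^2$ for boundary balls. By (i) and Lemma \ref{tele},
\[
Z_B^1(\xi)\ge-C\lambda_B'r_B^k\|\xi\|_B\qquad(\xi\ge0).
\]
Let $m_B=Z_B^1(1)+C'\lambda_B'r_B^k$ with $C'$ large. Then $m_B\ge0$. Applying the last inequality to $1-\xi_x$ shows that $Z_B^1(\xi_x)\le m_B$ whenever $r_B\le Rr_j$. By Lemma \ref{lin}(i), $L_0^1(1)\to0$ as $n\to\infty$. So \eqref{star} and \eqref{lambda} give
\begin{equation}\label{totalmass}
\sum_{B\in\cG}m_B=L_0^1(1)+C'\sum_{B\in\cG}\lambda_B'r_B^k\lesssim\tau^2.
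\end{equation}

Let $x\in A$ and $r_i=Rr_j$. Then $\chi_i=1$ on $\supp\xi_x$. By \eqref{chain} and Lemma \ref{lin}(iii), $L_i^1(\xi_x)=\cD_\sigma(\xi_x)+O(\tau^2r_i^k)$. Hence (ii) and \eqref{star} give
\[
\tau r_i^k\lesssim L_i^1(\xi_x)\le\sum\{m_B:x_B\in B(x,3r_i)\}.
\]
Choose disjoint balls among the $B(x,3r_i)$ whose fivefold enlargements cover $A$. With \eqref{totalmass} we get $\tau\mu(A)\lesssim\tau^2$. This proves \eqref{survive}.

\subsection{Conditions (b) and \eqref{alphasum} are equivalent}\label{sec:b}
Assume \eqref{alphasum}. Then $\alpha(x,r)\to0$ at almost every point, so all blow-ups there are flat. Theorem \ref{rect}(2) shows that $E$ is rectifiable. Together with $\beta_\mu\le\alpha$ and \eqref{mono}, this gives (b).

Conversely, assume (b) and fix a small $\tau$. We use Theorem \ref{rect}(1) and Egorov's theorem. Any subset of $E$ of positive measure contains a compact $F$ of positive measure on which the blow-ups converge uniformly, their densities are nearly constant, and the tails of the Jones integral tend to zero uniformly. Divide $\mu$ by one of these densities. Then rescale by a small dyadic radius about a point of $F$ at which $\mu|_{\G\setminus F}$ has density zero. We obtain
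\begin{equation}\label{allflat}
\hat\alpha(x,r_j)\le\tau\qquad(x\in F,\ j\ge-1),
\end{equation}
together with (H2), $\mu(B(0,200)\setminus F)\le\tau^2$ and $\mu(F\cap B(0,1))\gtrsim1$. Define $F_j\subset F\cap B(0,1)$ by \eqref{live}. Proposition \ref{square} and Chebyshev's inequality give \eqref{survive}, and \eqref{alphasum} follows.

\subsection{Condition \eqref{alphasum} implies (c)}
Fix a small $\tau$. We know that $E$ is rectifiable. As in Section \ref{sec:b}, any subset of $E$ of positive measure contains a compact piece of positive measure which, after normalization, becomes a set $F\subset B(0,1)$ satisfying \eqref{live} for all $j$.

\emph{The case $\nu=\mu$.} We may assume that $\mathsf K$ is real valued. Take $K=(\varphi-\varphi\circ\delta_2)\mathsf K$ and $F_j=F$ for $j\le J$. We use only the second component of \eqref{star}, and omit the superscript. Put $f_j=\sum_{i<j}g_i$. If $u$ is a smooth bump adapted to a ball of radius $r_j$, then \eqref{star}, Lemma \ref{lin}(i) and \eqref{lambda} give
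\begin{equation}\label{tail}
\Big|\int u\,(f-f_j)\,d\mu\Big|\lesssim\tau r_j^k.
\end{equation}

We claim that $\|f\|_{L^2(\mu)}\lesssim1$, uniformly in $J$. Applying \eqref{star} with $\xi=g_i$, we have
\[
\|f\|_2^2=\sum_i\|g_i\|_2^2+2\sum_iL_{i+1}(g_i)-2\sum_j\sum_{B\in\cG_j}Z_B(f_j).
\]
Near a ball $B$ of generation $i$ or $i+1$, write $K_{r_i}\mu=K_{r_i}\sigma_B+K_{r_i}(\mu-\sigma_B)$. The first term vanishes on $P_B$ and is $O(|\ell_B|/r_i)$. The second has norm $\|\cdot\|_B$ at most $C\alpha_B$. By Lemma \ref{lin}(i),(iv), the first two sums are $O(\cE)=O(\tau)$.

For $B\in\cG_j$ let $c_B=r_B^{-k}\int u_Bf_j\,d\mu$. Summing a geometric series gives $\|f_j-c_B\|_B\lesssim1$. By \eqref{tail}, $|c_B|\le r_B^{-k}\int u_B|f|\,d\mu+C$. So the last sum is at most
\[
C\sum_B\lambda_B\int u_B(1+|f|)\,d\mu\lesssim1+\|f\|_2.
\]
This proves the claim.

Let $f^\infty$ be a weak limit of $f$ in $L^2(\mu)$ as $J\to\infty$. It still satisfies \eqref{tail}. Let $x\in F$ be a Lebesgue point of $f^\infty$ at which the blow-ups converge. Let $u\ge0$ be a bump adapted to $B(x,r_j)$, with $\int u\,d\mu=r_j^k$. For $i<j$, the difference $r_j^{-k}\int ug_i\,d\mu-g_i(x)$ is $O(2^{i-j})$. For fixed $j-i$ it tends to $0$ as $j\to\infty$, because $K$ is null. Hence $r_j^{-k}\int uf_j\,d\mu-f_j(x)\to0$, and
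\[
\limsup_{j\to\infty}|f_j(x)-f^\infty(x)|\lesssim\tau.
\]
Undoing the normalization, the partial sums of $\sum_jK_{r_j}\mu(x)$ have limiting oscillation $O(\tau\,\Theta^*(\mu,x))$ almost everywhere on $E$. As $\tau$ is arbitrary, the series converges.

For $r_{j+1}<\ve\le r_j$, the sharp truncation at $\ve$ differs from $\sum_{i<j}K_{r_i}\mu(x)$, summed over all integers $i<j$, by
\[
\int\big[(\one_{\{\|\cdot\|>\ve/r_j\}}-1+\varphi)\,\mathsf K\big](y^{-1})\,d\mu_{x,r_j}(y).
\]
The integrand is bounded, compactly supported and odd under $\delta_{-1}$. By scaling, the spheres of the norm are null for the flat limit of $\mu_{x,r_j}$. So this difference tends to $0$, and (c) holds for $\nu=\mu$.

\emph{General $\nu$.} We first show that for every finite positive measure $\nu$,
\begin{equation}\label{anynu}
\sum_{j\ge0}\beta_\nu(x,r_j)^2<\infty\qquad\text{for $\mu$-a.e.\ }x\in E.
\end{equation}
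Work on a normalized piece $F$, and let $\ell_{x,j}$ belong to a minimizer for $\alpha(x,r_j)$. Lemma \ref{planes} gives $|\ell_{x,j}(x)|\lesssim\sum_{i\ge j}r_i\alpha(x,r_i)$ for $x\in F$. Let $y\in B(x,r_j)$, and let $y'$ be a nearest point of $F$ to $y$. Since $(x,r_j)$ is inside $(y',r_{j-1})$, the same lemma gives
\[
|\ell_{x,j}(y)|\lesssim d(y,F)+\sum_{i\ge j-1}r_i\,\alpha(y',r_i).
\]
By Cauchy--Schwarz, Fubini's theorem and \eqref{live},
\begin{align*}
\int_F\sum_{j\ge0}\beta_\nu(x,r_j)^2\,d\mu(x)
&\lesssim\int\sum_{\substack{j\ge0\\ r_j>d(y,F)}}\Big(\frac{d(y,F)^2}{r_j^2}+\sum_{i\ge j-1}2^{j-i}\alpha(y',r_i)^2\Big)\,d\nu(y)\\
&\lesssim\nu(\G).
\end{align*}
This proves \eqref{anynu}.

Apply \eqref{anynu} to $\mu+\nu$. After removing an $\cH^k$-null set from $E$, this measure has positive finite upper density on $E$ and satisfies (b). By Section \ref{sec:b} and the previous case, its principal values exist almost everywhere on $E$. Subtracting those of $\mu$ gives (c) for positive $\nu$, and the general case follows by linearity. The proof of Theorem \ref{main} is complete. \qed

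\section{Sets of finite measure and removability}\label{sec:rem}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
We have $0<\Theta^*(\mu,\cdot)<\infty$ almost everywhere on $E$. By Theorem \ref{main}, the subset of $E$ on which $\cR_\ve\mu$ converges is rectifiable. This proves (1) and one direction of (2).

Let $E\subset\HH^n$ be rectifiable, with $n\ge2$. A $C^1_\G$ hypersurface is locally contained in an entire intrinsic Lipschitz graph \cite{FSS11}, so countably many such graphs $\Sigma$ cover almost all of $E$. By \cite[Theorem 1.2]{CLY1}, for each ball $B(y,R)$,
\[
\int_{\Sigma\cap B(y,R)}\int_0^R\beta_{\cH^k|_\Sigma}(x,r)^2\,\frac{dr}r\,d\cH^k(x)\lesssim_\Sigma R^k.
\]
Hence $\cH^k|_{E\cap\Sigma}$ satisfies (b) on $E\cap\Sigma$. Apply (c) with $\nu=\mu$.
\end{proof}

Recall that a closed set $C$ is \emph{removable} if, for every domain $D$, each locally Lipschitz function on $D$ that is harmonic in $D\setminus C$ is harmonic in $D$. Closed subsets of removable sets are removable. We need two known results.

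The first is \cite[Theorem 1.3]{CLZ}, valid in every Carnot group. Suppose a nonzero Radon measure satisfies $\mu(B(x,r))\lesssim r^k$, its support has locally finite $\cH^k$ measure, and the Riesz transform is bounded on $L^2(\mu)$. Then $\supp\mu$ is not removable.

The second is Nikishin's theorem, combined with Banach's continuity principle \cite[Chapter VI]{GR}. Let $\mu$ be finite and $1\le p\le2$. Suppose the maximal operator of a sequence of bounded linear operators on $L^p(\mu)$ is finite almost everywhere for every function in $L^p(\mu)$. Then it is of weak type $(p,p)$ outside a set of arbitrarily small measure.

\begin{proof}[Proof of Corollary \ref{cor:rem}]
Apply (c) to the kernels $\mathsf R(p)$ and $\mathsf R(p^{-1})$, with the symmetric norm $\rho$ and with $\nu=g\mu|_E$, $g\in L^1(\mu)$. The maximal truncations of the Riesz transform and of its adjoint are then finite almost everywhere on $E$. It suffices here to take rational truncation radii.

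By Nikishin's theorem there is a compact $F\subset E$, with $\mu(E\setminus F)$ as small as we like, on which both maximal operators are of weak types $(1,1)$ and $(2,2)$. By interpolation, the truncated transforms and their adjoints are uniformly bounded on $L^{3/2}(\mu|_F)$. Duality gives uniform bounds on $L^3(\mu|_F)$, and a second interpolation gives them on $L^2(\mu|_F)$.

Shrinking $F$ slightly, we may assume that $\mu|_F(B(x,r))\lesssim r^k$ for all balls, and that $\Theta^*(\mu,\cdot)$ is bounded below on $F$. Then $\cH^k(F)<\infty$. By \cite[Theorem 1.3]{CLZ}, $\supp(\mu|_F)$ is not removable, and neither is any closed set containing it.
\end{proof}

\end{document}
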